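\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Lefschetz isomorphism theorems for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The automorphic Lefschetz properties assert that a cohomology class of low degree on a congruence manifold is detected by totally geodesic submanifolds. We prove the other half of the Lefschetz theorem, which describes the image of restriction.

Let $M$ be a closed congruence hyperbolic $n$-manifold of simplest type and $Z$ an immersed totally geodesic hypersurface of large volume. For $k<(n-1)/2$, restriction identifies $H^k(M)$ with the space of classes on $Z$ whose two branches agree along the double locus. It is still injective for $k=(n-1)/2$. The same $Z$ serves for all congruence covers of $M$, and both ranges are then optimal. We prove a similar theorem in low degree for $SO(p,q)$ with $p\ge3$, valid in all finite covers.

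The proof combines equidistribution, a spectral gap, and a gluing theorem for cohomological representations that is obtained from boundary values.
\end{abstract}

\tableofcontents

\section{Introduction}

Cohomology has real coefficients throughout. Let $M$ be a smooth projective variety and $D$ an ample divisor with normal crossings. Let $Z$ be the normalization of $D$, and $Z^{(2)}$ the manifold of ordered pairs of distinct branches of $D$. The two projections $Z^{(2)}\to Z$ give a complex
\begin{equation}\label{L}
0\longrightarrow H^k(M)\longrightarrow H^k(Z)\xrightarrow{\ \mathrm{pr}_1^*-\mathrm{pr}_2^*\ }H^k(Z^{(2)}).
\end{equation}
The hyperplane theorem and Deligne's theory of weights \cite{De} give the following statement.

\medskip\noindent\textbf{Lefschetz theorem.}
\emph{The restriction $H^k(M)\to H^k(Z)$ is \textbf{injective} for $k\le\frac12\dim_\R Z$, and (\ref{L}) is \textbf{exact} for $k<\frac12\dim_\R Z$. The preimage of $D$ has the same properties in every finite cover of $M$.}

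\medskip
Bergeron \cite{B03,B} found that the injectivity has an analogue for arithmetic manifolds with no complex structure. The aim of this paper is to establish the exactness for such manifolds, together with the uniformity in covers.

\subsubsection*{The objects}

Let $\R^{p,m}$ carry a quadratic form that is negative on $\R^p$ and positive on $\R^m$. Put $G_m=SO_0(p,m)$ and $K_m=SO(p)\times SO(m)$. Let $X_m=G_m/K_m$ be the space of negative $p$-planes, with base point $o$. We fix $q\ge3$ and write
\[
G=G_q,\qquad H=G_{q-1},\qquad H'=G_{q-2},\qquad X=X_q .
\]
A \emph{hyperplane} is a $G$-translate of $X_{q-1}$, that is, the set of negative $p$-planes orthogonal to a positive vector. It has codimension $p$.

Let $M=\Gamma\bs X$ be a closed manifold. A $\Gamma$-stable locally finite set $\cY$ of hyperplanes defines closed manifolds
\[
Z=\Gamma\bs\{(Y,x):x\in Y\in\cY\},\qquad
Z^{(2)}=\Gamma\bs\{(Y,Y',x):Y\ne Y'\in\cY,\ x\in Y\cap Y'\}.
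\]
We call $Z$ a \emph{hyperplane section} of $M$ and $Z^{(2)}$ its \emph{double locus}. We do not assume that $Z$ is connected. The complex (\ref{L}) is defined as before, and the same $\cY$ induces a hyperplane section in each finite cover of $M$.

When $p=1$, $X$ is hyperbolic space of dimension $n=q$. Take an anisotropic quadratic space $V$ over a totally real field, of signature $(n,1)$ at one real place and definite at the others. We call $\Gamma\bs X$ a \emph{congruence manifold} if $\Gamma\subset O(V)$ is torsion-free, preserves $X$, and contains with finite index a congruence subgroup. A hyperplane with cocompact stabilizer in $\Gamma$ is defined over the ground field. So the components of $Z$ and $Z^{(2)}$ are again congruence manifolds.

\subsubsection*{Earlier work}

The known results concern the \emph{virtual restriction} map from $H^k(M)$ to the product of the groups $H^k(Z)$ over all connected hyperplane sections. In the Hermitian case its injectivity was studied by Harris and Li \cite{HL} and proved by Venkataramana \cite{Ve}. Degree one goes back to Raghunathan and Venkataramana \cite{RV}. For $O(p,q)$ in low degree, injectivity is \cite[Th\'eor\`eme 1.4]{B}, where sections of both types $O(p,q-1)$ and $O(p-1,q)$ are used. For congruence hyperbolic manifolds and $k\le(n-1)/2$ it was conjectured in \cite{B03} and proved by Bergeron and Clozel \cite{BC}. Nair and Rai \cite{NR} treat non-compact quotients. Bergeron, Haglund and Wise \cite{BHW} extend classes from a hypersurface to a finite cover, which in general is not a congruence cover.

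In the non-Hermitian theorems above, the sections needed to detect a class depend on its level, and the image of restriction is not described.

\subsubsection*{Statement of the main results}

\begin{thm}\label{A}
Let $M_0$ be a congruence hyperbolic manifold of dimension $n\ge3$. There is a constant $v$ with the following property. Let $Z_0$ be a hyperplane section of $M_0$ of volume $>v$, let $M$ be any congruence cover of $M_0$, and let $Z$ be the induced section of $M$. Then
\begin{enumerate}
\item for $k\le(n-1)/2$, the restriction $H^k(M)\to H^k(Z)$ is \textbf{injective};
\item for $k<(n-1)/2$, the complex (\ref{L}) is \textbf{exact}.
\end{enumerate}
\end{thm}

So a totally geodesic hypersurface of large volume behaves like an ample divisor, in the same degrees. The analogue of the hyperplane theorem itself is elementary here, because the image of a large $Z$ cuts $M$ into convex cells. The content of the theorem is the passage from this image to $Z$, for which there is no theory of weights. Neither range can be enlarged.

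\begin{prop}\label{sharp}
Let $Z_0$ be any hyperplane section of $M_0$. In all sufficiently deep members of a tower of principal congruence covers, restriction fails to be injective for $k=n/2$, and (\ref{L}) fails to be exact for $k=(n-1)/2$.
\end{prop}

In higher rank no congruence hypothesis is needed.

\begin{thm}\label{B}
Let $p\ge3$ and let $M_0=\Gamma_0\bs X$ be a closed manifold with $\Gamma_0\subset SO_0(p,q)$. There is a constant $v$ such that, for every hyperplane section of $M_0$ of volume $>v$ and every finite cover $M$ of $M_0$, the complex (\ref{L}) is \textbf{exact} whenever
\[
k\le q-3\quad\text{and}\quad p+2\lfloor k/p\rfloor\le q-3 .
\]
\end{thm}

If $q\ge3p+3$, the second inequality follows from the first. The two theorems determine the image of virtual restriction.

\begin{cor}\label{image}
Let $M$ and $k$ be as in Theorem \ref{A}(2) or Theorem \ref{B}. In the latter case assume that $M$ has hyperplane sections of arbitrarily large volume. Suppose that a class of degree $k$ is given on each connected hyperplane section. These classes are the restrictions of a class on $M$ if and only if they agree on all intersections and self-intersections. That class is then unique.
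\end{cor}

Iterating Theorem \ref{A} gives a presentation of the cohomology that is independent of the level.

\begin{cor}\label{pres}
Let $M_0=\Gamma_0\bs X$ be a congruence hyperbolic $n$-manifold and $1\le k\le n/2-1$. There is a $\Gamma_0$-stable locally finite set $\mathcal S$ of totally geodesic subspaces of $X$, of dimensions $2k$ and $2k+1$, with the following property. For every congruence cover $\Gamma\bs X$ of $M_0$, restriction identifies $H^k(\Gamma\bs X)$ with the space of $\Gamma$-equivariant families
\[
\beta_S\in H^k(\Gamma_S\bs S)\qquad(S\in\mathcal S)
\]
that are compatible with inclusions.
\end{cor}

Here $\Gamma_S$ is the stabilizer of $S$, and compatibility is tested on common finite covers. Dually, $H_k$ has generators in dimension $2k$ and relations in dimension $2k+1$. This is a rank one counterpart of central stability in the sense of Putman \cite{Pu}.

\medskip
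The proof goes from global to local, as do those of \cite{BS,HL,B}. Suppose that (\ref{L}) fails to be exact along a sequence of equidistributing sections. The offending classes have a limit $\varphi$, which is a harmonic cochain of $H$ with values in a unitary representation of $G$. An energy computation on the double locus, in the spirit of Garland \cite{Gar}, shows that no mass is lost in the limit. It also shows that $\varphi$ has a rotational symmetry. The main local result (Theorem \ref{local}) says that this symmetry forces $\varphi$ to come from a harmonic cochain of $G$, and this is a contradiction.

Theorem \ref{A} uses the spectral gap of \cite{BC}, and through it Arthur's classification. For the weighted fundamental lemma on which the latter rests, see \cite{HD}. Theorem \ref{B} does not use the trace formula.

\section{Cohomological representations}

From now on $p=1$ or $p\ge3$. Unitary representations act on real Hilbert spaces. We complexify them when convenient, extending the scalar product bilinearly.

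\subsection{Cochains}

Fix $i\ge0$ and put $k=pi$. The tangent space of $X_m$ at $o$ is $\mathfrak p_m=\R^p\otimes\R^m$. For an isotropic $i$-plane $I\subset\C^m$, let $e(I)$ be a generator of $\bigwedge^k(\C^p\otimes I)$. These vectors span the complexification of a subspace $V_m\subset\bigwedge^k\mathfrak p_m$, and $V_{m-1}\subset V_m$. If $p=1$ and $2k\le m$, then $V_m=\bigwedge^k\mathfrak p_m$.

A \emph{cochain} of $G_m$ with values in a unitary representation $(\tau,\cH)$ is a $K_m$-map $c:V_m\to\cH$. Cochains form a Hilbert space. By Kuga's lemma, minus the Casimir acts on it as the Hodge Laplacian $\Delta\ge0$. We call $\ker\Delta$ the space of \emph{harmonic} cochains and write $P$ for the projection onto it. The restriction of $c$ to $V_{m-1}$ is a cochain $c|$ of $G_{m-1}$.

Let $N=\Lambda\bs X_m$ be closed. Cochains with values in $L^2(\Lambda\bs G_m)$ are the $k$-forms on $N$ that factor through $V_m$. The harmonic ones form the \emph{strongly primitive} cohomology $H^{(i)}(N)$. For $p=1$ and $2k\le m$ this is all of $H^k(N)$.

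Call $m$ \emph{admissible} if
\[
m\ge2k\quad(p=1),\qquad\qquad i=0\ \text{ or }\ m>p+2i\quad(p\ge3).
\]
We use the following part of the classification of Vogan and Zuckerman \cite{VZ}; see also \cite[Ch.~VI]{BW}.

\begin{prop}\label{VZ}
Let $m$ be admissible, with $m>2k$ if $p=1$. There is a unique irreducible unitary representation $A_m$ of $G_m$ with a non-zero harmonic cochain, and it contains $V_m$ once. Hence every non-zero harmonic cochain generates a copy of $A_m$.
\end{prop}

Let $f$ be the Fourier transform of a smooth, even, non-negative, compactly supported function of integral $1$ on $\R$. Then $f(0)=1$, and $|f|<1$ elsewhere. Put
\[
T_s=f(s\sqrt\Delta)\qquad(s\ge0).
\]
Then $T_s\to P$ strongly as $s\to\infty$. For $s>0$, finite propagation speed shows that $T_s$ is integration against a smooth compactly supported matrix-valued function on $G_m$, the same for all $\tau$.

A harmonic cochain satisfies $c=T_1c$. Composing kernels, we find for each $s\ge0$ a continuous compactly supported matrix-valued function $A_s$ on $G_m$ such that
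\begin{equation}\label{As}
T_s(c|)=\tau(A_s)c\qquad\text{for all harmonic }c .
\end{equation}
If $m-1$ is admissible, Proposition \ref{VZ} gives constants $\kappa_s,\kappa\in[0,1]$, depending on $m$, with
\begin{equation}\label{kappa}
\|T_s(c|)\|^2=\kappa_s\|c\|^2,\qquad\|P(c|)\|^2=\kappa\|c\|^2,\qquad\lim_{s\to\infty}\kappa_s=\kappa,
\end{equation}
for all harmonic $c$.

\subsection{Isolation}

\begin{prop}\label{gap}
There are numbers $\delta_s$, tending to $0$ as $s\to\infty$, with the following property. Let $m\le q$ be admissible and let $b$ be a cochain on a closed quotient $N$ of $X_m$, with $Pb=0$. If $p=1$, assume that $N$ is a congruence manifold, and that either $b$ is closed or $m\ge2k+2$. Then $\|T_sb\|\le\delta_s\|b\|$.
\end{prop}

\begin{proof}
It is enough to find $\varepsilon>0$ such that the spectral measure of $b$ is supported in $[\varepsilon,\infty)$.

Let $p=1$. By \cite[Th\'eor\`eme 1.3]{BC}, the non-zero eigenvalues on $j$-forms of congruence $m$-manifolds are uniformly bounded below for $j\le m/2-1$. This settles the case $m\ge2k+2$. If $b$ is closed then it is exact, so its eigenvalues occur in degree $k-1\le m/2-1$.

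Let $p\ge3$. Then $A_m$ is isolated in the unitary dual of $G_m$, by Vogan's theorem \cite{Vo} in the form \cite[Proposition 4.2]{B}. A sequence of irreducible representations containing $V_m$, with Casimir eigenvalues tending to $0$, has a limit point containing $V_m$ with Casimir eigenvalue $0$. This limit point is $A_m$, so those eigenvalues are eventually $0$.
\end{proof}

\subsection{Reduction to strongly primitive classes}

\begin{lem}\label{prim}
Let $p\ge3$ and $j\le q-3$. The complex (\ref{L}) in degree $j$ has a finite filtration whose graded pieces are sums of copies of the complexes
\begin{equation}\label{Lprim}
0\to H^{(i)}(M)\to H^{(i)}(Z)\to H^{(i)}(Z^{(2)}),\qquad pi\le j .
\end{equation}
The maps in (\ref{Lprim}) are induced by $c\mapsto P(c|)$.
\end{lem}

\begin{proof}
Let $m\in\{q-2,q-1,q\}$, so that $j<m$. A cohomological representation $A_{\mathfrak q}$ of $G_m$ is defined by an element of the complexification of $\mathfrak{so}(p)\oplus\mathfrak{so}(m)$ with real eigenvalues $z$ on $\C^p$ and $w$ on $\C^m$. Its lowest degree of cohomology is the number of pairs with $z+w>0$.

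Suppose that some eigenvalue $z_0$ is positive, and let $b$ be the multiplicity of $z_0$ in $\C^m$. The two eigenvalues $\pm z_0$ contribute $m-b$ pairs. As $p\ge3$, there is a third eigenvalue $z\ge0$, and it contributes at least $b$ pairs. The lowest degree is then at least $m$.

So only representations with all $z=0$ occur in degree $j$. They have lowest $K$-type $V_m$ for some $i$, and their Levi subgroup is $SO_0(p,m-2i)$ times a compact group. By \cite{VZ}, the cohomology of such a representation is that of the Grassmannian of oriented $p$-planes in $\R^{p+m-2i}$, shifted by $pi$. Invariant forms act on it by restriction. In degrees $<m-2i$ this Grassmannian has the cohomology $\mathcal R$ of $BSO(p)$, and $j-pi<m-2i$. Matsushima's formula therefore gives
\[
H^j(N)=\bigoplus_{pi\le j}\mathcal R^{j-pi}\otimes H^{(i)}(N)
\]
for each closed quotient $N$ of $X_m$. Here $\mathcal R$ acts through the characteristic forms of the tautological $p$-plane bundle. Restriction is $\mathcal R$-linear, so it preserves the partial sums over $i\le i_0$. These form the required filtration.
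\end{proof}

For $p=1$, the complex (\ref{Lprim}) is (\ref{L}) in degree $k=i$.

\section{Restriction of cohomological representations}

Let $r_\theta\in K_q$ be the rotation through $\theta$ in the plane of the last two coordinates. It commutes with $H'$.

\begin{thm}\label{local}
\begin{enumerate}
\item If $m-1$ is admissible, the constant $\kappa$ of (\ref{kappa}) is positive.
\item Suppose that $q-2$ is admissible. Let $\pi$ be a unitary representation of $G$, and $\varphi$ a harmonic cochain of $H$ with values in $\pi$. Assume that $P(\varphi|)$ is fixed by $\pi(r_\theta)$ for all $\theta$. Then $\varphi=P(\alpha|)$ for some harmonic cochain $\alpha$ of $G$.
\end{enumerate}
\end{thm}

Part (1) is known; see \cite{B03,SV} and \cite[Th\'eor\`eme 5.3]{B}. It comes out of our proof of (2). When $i=0$, harmonic cochains are invariant vectors, and the theorem holds because $H$ and the $r_\theta$ generate $G$. We assume $i\ge1$ for the rest of this section.

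We shall use Cowling's domination theorem \cite{Co}:

\medskip\noindent\textbf{(C)}
\emph{Let $\phi$ be a positive spherical function on $G_m$, and $\tau$ a unitary representation. Suppose that $\la\tau(g)v,w\ra=O(\phi(g))$ for $v,w$ in a dense subspace. Then for all $v,w$, the root mean square of $\la\tau(k_1gk_2)v,w\ra$ over $k_1,k_2\in K_m$ is at most $\|v\|\,\|w\|\,\phi(g)$.}

\subsection{The hyperbolic case}

Let $p=1$. A cochain $c$ and a vector $w$ define a $k$-form $c_w$ on $X_m$ by
\[
(g^*c_w)_o(\xi)=\la\tau(g)c(\xi),w\ra .
\]
The map $c\mapsto c_w$ commutes with $d$ and $d^*$, and $g^*c_w=c_{\tau(g)^{-1}w}$. Let $\overline X_m$ be the closed Poincar\'e ball. The next two lemmas are in the line of \cite{Ga,Pa}.

\begin{lem}\label{bv}
Let $2k<m$, let $c$ be harmonic and let $w$ be a smooth vector. Then $c_w$ extends continuously to $\overline X_m$. Its restriction $\partial c_w$ to the boundary sphere is a smooth form that depends continuously on $w\in\cH^\infty$. If $\partial c_w=0$, then $c_w=0$.
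\end{lem}

\begin{proof}
Finitely many upper half-space charts $(x,y)$, with $|x|\le1$ and $0<y\le1$, cover a neighbourhood of the boundary. In one of them write $c_w=a+dy\wedge b$, and put $\mu=m-2k\ge1$. Since $c_w$ is closed and coclosed,
\[
\partial_ya=d_xb,\qquad\partial_y(y^{-\mu}b)=y^{-\mu}d_x^*a .
\]
In this proof $O(y^s)$ is a bound on the Euclidean coefficients and on all their $x$-derivatives, with constants that are continuous seminorms of $w$. Differentiating in $x$ replaces $w$ by a derivative of $w$, and $c_w$ has bounded hyperbolic norm. So $a$ and $b$ are $O(y^{-k})$.

By the second equation, $a=O(y^s)$ implies $b=O(y^t)$ for all $t<\min(s+1,\mu)$. By the first, $b=O(y^t)$ implies $a=O(y^{t+1})$ if $t<-1$. If $t>-1$, it implies $a=a_0(x)+O(y^{t+1})$ with $a_0$ smooth. After finitely many steps we find $a\to a_0$ and $b\to0$ as $y\to0$.

If $a_0=0$, the iteration continues and gives $a,b=O(y^t)$ for all $t<\mu$. The hyperbolic norm of $c_w$ is then $O(y^{k+t})$, so $c_w$ is square integrable. There is no non-zero $L^2$ harmonic $k$-form on $X_m$ for $2k<m$ \cite{Do}.
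\end{proof}

In particular $|c_w|=O(e^{-kr})$, where $r$ is the distance to $o$.

\begin{lem}\label{res1}
Let $2k\le m-1$, let $c$ be a harmonic cochain of $G_m$, and put $c'=P(c|)$. For $w\in\cH^\infty$ and every smooth $(m-k-2)$-form $\zeta$ on $\overline X_{m-1}$,
\[
\int_{X_{m-1}}c'_w\wedge d\zeta=(-1)^k\int_{\partial X_{m-1}}\partial c_w\wedge\zeta .
\]
\end{lem}

\begin{proof}
We may assume that $c$ generates $\tau$. Then $\tau$ has a dense set of matrix coefficients that are $O(e^{-kr})$. Since $2(k-1)<m-2$, we can choose $u$ with
\[
\max\Big(2,\frac{m-2}k\Big)<u<\frac{m-2}{k-1},
\]
the upper bound being $\infty$ if $k=1$. Apply (C) to $G_{m-1}$ and the spherical function of parameter $\max(0,\frac{m-2}2-k)$. It shows that for every cochain $e$ of $G_{m-1}$, of any degree, $e_w$ lies in $L^u(X_{m-1})$ with norm $O(\|e\|)$.

The hyperbolic norm of $d\zeta$ is $O(e^{-(m-1-k)r})$. By the upper bound on $u$, it lies in the dual space $L^{u/(u-1)}$. So
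\[
e\longmapsto\int_{X_{m-1}}e_w\wedge d\zeta
\]
is a continuous linear form on $k$-cochains. It vanishes on $db$ for every smooth $(k-1)$-cochain $b$, by Stokes' theorem, because $b_w\wedge d\zeta$ and its differential are integrable on a complete manifold.

The cochain $c|$ is closed, so $c|-c'$ is a limit of such coboundaries. We may therefore replace $c'$ by $c|$ in the integral. Stokes' theorem on $\overline X_{m-1}$ and Lemma \ref{bv} then give the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local} for $p=1$]
(1) If $P(c|)=0$, Lemma \ref{res1} shows that every $\partial c_w$ restricts to zero on $\partial X_{m-1}$. Translating $w$, it restricts to zero on every hypersphere. Since $k\le m-2$, this gives $\partial c_w=0$, and so $c=0$.

\smallskip
(2) Here $2k\le q-2$, and so $k\le q-3$. Let $w$ be a $G$-smooth vector. For $g\in G$, let $\eta_{w,g}$ be the form on the cooriented hypersphere $g\,\partial X_{q-1}$ defined by
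\[
g^*\eta_{w,g}=\partial\varphi_{\pi(g)^{-1}w}.
\]
It depends only on $gH$.

\emph{Gluing.} Put $v=P(\varphi|)$. By Lemma \ref{res1}, the restriction of $\partial\varphi_w$ to $\partial X_{q-2}$ is determined by $v_w$. The hypothesis gives $v_{\pi(r_\theta)^{-1}w}=v_w$. Hence $\eta_{w,g}$ and $\eta_{w,gr_\theta}$ agree on $g\,\partial X_{q-2}$. In other words, the forms attached to two hyperspheres that cross transversally agree on their intersection.

Let $\xi_1,\dots,\xi_k$ be tangent vectors at a point of $\partial X$. Two hyperspheres tangent to these vectors either cross each other transversally, or both cross a third such hypersphere transversally, since $k\le q-3$. So $\eta_{w,g}(\xi_1,\dots,\xi_k)$ does not depend on the hypersphere; call it $\eta_w(\xi_1,\dots,\xi_k)$. This function is alternating. It is multilinear because any $k+1$ vectors are tangent to a common hypersphere.

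Thus $\eta_w$ is a $k$-form on $\partial X$, and $g^*\eta_w=\eta_{\pi(g)^{-1}w}$. Its value at a fixed point is continuous in $w$. So $\eta_w$ is smooth, and $w\mapsto\eta_w$ is continuous and $G$-equivariant.

\emph{Extension to the interior.} For $\xi\in\mathfrak p_q$ let $\bar\xi$ be the vector field it induces on $\partial X$, and let $\sigma$ be the $K_q$-invariant probability measure. The formula
\[
\la a(\xi_1\wedge\dots\wedge\xi_k),w\ra=\int_{\partial X}\eta_w(\bar\xi_1,\dots,\bar\xi_k)\,d\sigma
\]
defines a $K_q$-map $a$ from $V_q$ to the distribution vectors of $\pi$. The Casimir acts by $0$ on $j$-forms on $\partial X$ for $j\le k$. Indeed it acts by a scalar in each of these degrees, it commutes with $d$, and it kills constants. So the values of $a$ are $K_q$-finite and killed by the Casimir. By elliptic regularity they are smooth vectors, and $a$ is a harmonic cochain.

We compute $\partial a_w$ at the origin of an upper half-space chart. For a horizontal vector $\xi$ at $o=(0,1)$ we have
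\[
\bar\xi(z)=B_z\xi=\tfrac12(1+|z|^2)\xi-(z\cdot\xi)z,\qquad d\sigma=C(1+|z|^2)^{1-q}dz .
\]
The horizontal Euclidean coefficients of $a_w$ at $(0,y)$ are
\[
\int(\eta_w)_{yz}(B_z\xi_1,\dots,B_z\xi_k)\,d\sigma(z).
\]
As $2k<q-1$, dominated convergence applies when $y\to0$. By rotation invariance the limit is $c_0(\eta_w)_0(\xi_1,\dots,\xi_k)$, where $c_0$ is a positive multiple of the integral of
\[
\operatorname{tr}\textstyle\bigwedge^kB_z=\displaystyle\Big(\frac{1+|z|^2}2\Big)^k\Big[\binom{q-2}k+\binom{q-2}{k-1}\frac{1-|z|^2}{1+|z|^2}\Big]>0 .
\]
So $\alpha=a/c_0$ is harmonic and $\partial\alpha_w=\eta_w$.

\emph{Conclusion.} Put $\varphi'=P(\alpha|)$. Since $2k<q-1$, Lemma \ref{bv} applies to $\varphi'$. By Lemma \ref{res1} and Stokes' theorem, $\partial\varphi'_w$ is the restriction of $\eta_w$ to $\partial X_{q-1}$, which is $\partial\varphi_w$. Lemma \ref{bv} now gives $\varphi'=\varphi$.
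\end{proof}

\subsection{The case of higher rank}

Let $p\ge3$ and $m>p+2i$. Let $M_mAN_m$ be the standard minimal parabolic subgroup of $G_m$. The group $A$, with coordinates $t_1,\dots,t_p$, does not depend on $m$, and $M_m^0=SO(m-p)$. Let $E_m\subset V_m$ be spanned by the $e(I)$ with $I\subset\C^{m-p}$. It is irreducible under $M_m^0$, of highest weight $(p^i)$, and occurs once in $V_m$.

By \cite[Theorem 6.16]{VZ}, $A_m$ is the Langlands quotient attached to $E_m$ and the regular dominant parameter
\[
\nu_m=\Big(\frac{p+m}2-i-j\Big)_{1\le j\le p}.
\]
The character $\chi=e^{\rho-\nu_m}=e^{i(t_1+\dots+t_p)}$, where $i$ is our integer, does not depend on $m$. Let $\mathcal I_m$ be the principal series of parameter $-\nu_m$. Its unique irreducible subrepresentation is $A_m$. It contains $V_m$ once, and the Casimir acts on it by $0$.

Let $a_t$ tend to infinity along a regular ray in the positive chamber. For a cochain $c$, a smooth vector $w$ and $\xi\in E_m$, put
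\begin{equation}\label{ell}
\ell_c(w)(\xi)=\lim_{t\to\infty}\chi(a_t)\la\tau(a_t)c(\xi),w\ra
\end{equation}
when the limit exists. We recall three standard facts \cite[\S5.3]{Wa}.
\begin{itemize}
\item The $K_m$-finite coefficients of $A_m$ are $O(\phi_{\nu_m})$, and the spherical function $\phi_{\nu_m}$ is comparable to $\chi^{-1}$ on the closed positive chamber.
\item For smooth vectors $v,w$ of $A_m$, the limit of $\chi(a_t)\la\tau(a_t)v,w\ra$ exists and is continuous in $(v,w)$.
\item If $c\ne0$ is harmonic, then $\ell_c\ne0$.
\end{itemize}
Let $\mathcal B_m(\tau)$ be the space of continuous maps $\cH^\infty\to E_m^*$ that are $M_m$-equivariant and $N_m$-invariant, and transform under $A$ by $\chi$. By Frobenius reciprocity, $\mathcal B_m(\tau)=\operatorname{Hom}_{G_m}(\cH^\infty,\mathcal I_m)$. A continuous limit (\ref{ell}) lies in this space.

\begin{lem}\label{bij}
The map $c\mapsto\ell_c$ is a bijection from harmonic cochains onto $\mathcal B_m(\tau)$.
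\end{lem}

\begin{proof}
Compose the intertwiner attached to $\ell\in\mathcal B_m(\tau)$ with the projection of $\mathcal I_m$ onto $V_m$. This gives a $K_m$-map from $V_m$ to distribution vectors, killed by the Casimir. By elliptic regularity it is a harmonic cochain $c_\ell$. The map $\ell\mapsto c_\ell$ is injective, since every non-zero closed invariant subspace of $\mathcal I_m$ contains $V_m$. By Proposition \ref{VZ}, the composite $c\mapsto\ell_c\mapsto c_{\ell_c}$ is multiplication by a constant. The constant is non-zero because both maps are injective.
\end{proof}

\begin{lem}\label{res2}
Let $m-1>p+2i$, let $c$ be a harmonic cochain of $G_m$, and put $c'=P(c|)$. For every $G_m$-smooth $w$, the form $\ell_{c'}(w)$ is the restriction of $\ell_c(w)$ to $E_{m-1}$.
\end{lem}

\begin{proof}
We may assume that $\tau=A_m$. Let $\mathcal D$ be the space of cochains of $G_{m-1}$ whose values are $G_m$-smooth. It is a core for $\Delta$, and $\ell_e(w)$ exists for $e\in\mathcal D$.

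The $K_m$-finite coefficients of $\tau$ are $O(\chi^{-1})$, hence $O(\phi_{\nu_{m-1}})$ on $G_{m-1}$. Apply (C) to $G_{m-1}$ and use the Sobolev inequality on $K_{m-1}$. We get
\[
\chi(a_t)\,|\la\tau(a_t)e(\xi),w\ra|\le C_w\|e\|\,\|\xi\|
\]
for all cochains $e$ of $G_{m-1}$. So $\ell_e(w)$ exists for all $e$ and is continuous in $e$.

Let $\Omega'$ be the Casimir of $G_{m-1}$. For $e\in\mathcal D$, the functional $\ell_e$ defines a $G_{m-1}$-map from $\cH^\infty$ to $\mathcal I_{m-1}$. Therefore $\ell_{\Delta e}(w)=-\ell_e(\Omega'w)=0$. Since $c|-c'$ lies in the closure of $\Delta\mathcal D$, we conclude that $\ell_{c'}(w)=\ell_{c|}(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local} for $p\ge3$]
(1) If $P(c|)=0$, every $\ell_c(w)$ vanishes on $E_{m-1}$. By $M_m$-equivariance $\ell_c=0$, and so $c=0$.

\smallskip
(2) Let $u=\mu e_q$ be a unit vector of $\R^{q-p}$, where $\mu\in SO(q-p)$ and $e_q$ is the last basis vector. For an isotropic $i$-plane $I\subset\C^{q-p}$ orthogonal to $u$ and a $G$-smooth vector $w$, put
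\[
\ell_u(w)(e(I))=\ell_\varphi(\pi(\mu)^{-1}w)(\mu^{-1}e(I)).
\]
This does not depend on $\mu$. Let $W_I$ be the space of real vectors of $\R^{q-p}$ orthogonal to $I$; it has dimension $q-p-2i\ge3$. Two unit vectors of $W_I$ have the form $\mu e_q$ and $\mu r_\theta e_q$, with $\mu^{-1}I\subset\C^{q-p-2}$. By Lemma \ref{res2} and the invariance of $P(\varphi|)$, the value $\ell_u(w)(e(I))$ is therefore independent of $u\in W_I$. Call it $\ell(w)(e(I))$.

This defines a section of a homogeneous line bundle on the variety of isotropic $i$-planes. The section is smooth, by equivariance. It is holomorphic on each subvariety $\{I\perp u\}$, and at each point the tangent spaces of these subvarieties span the whole tangent space. So it is holomorphic, and $\ell(w)\in E_q^*$ by the Borel--Weil theorem.

The map $\ell$ is continuous and has the required equivariance under $M_qA$. Its value on $e(I)$ is invariant under the stabilizer in $N_q$ of each $u\in W_I$, and these stabilizers generate $N_q$. Thus $\ell\in\mathcal B_q(\pi)$. By Lemma \ref{bij}, $\ell=\ell_\alpha$ for a harmonic cochain $\alpha$. By Lemma \ref{res2}, $\ell_{P(\alpha|)}=\ell_\varphi$. Lemma \ref{bij} then gives $P(\alpha|)=\varphi$.
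\end{proof}

\section{Geometry of large hyperplane sections}

Let $\Gamma\subset G$ be a torsion-free cocompact lattice and let $\cY$ define a hyperplane section $Z$. Fix Haar measures on $G$, $H$ and $H'$. \emph{All integrals over quotients by $\Gamma$ are divided by $\operatorname{vol}(\Gamma\bs G)$.} We write $R$ for right translation.

The set
\[
\widetilde Z=\{g\in G:gX_{q-1}\in\cY\}
\]
is a union of $H$-cosets, one for each unit normal vector of a member of $\cY$. Let $\nu$ be $\lambda$ times the sum of the Haar measures of these cosets. The constant $\lambda$ is chosen so that $\Gamma\bs\widetilde Z$ has mass $1$. It does not change when $\Gamma$ is replaced by a subgroup of finite index.

\subsection{Equidistribution}

\begin{lem}\label{MS}
Consider a sequence of hyperplane sections of a fixed $\Gamma_0\bs X$ whose volumes tend to infinity. For each $F\in C_c(G)$,
\begin{equation}\label{equi}
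\sup_{x\in G}\Big|\int F(x^{-1}y)\,d\nu(y)-\int_GF\Big|\longrightarrow0 .
\end{equation}
The convergence is uniform for $F$ in a compact set of functions with supports in a fixed compact set.
\end{lem}

\begin{proof}
The group $H$ is generated by unipotent elements, is maximal among the proper connected subgroups of $G$, and has finite index in its normalizer. By the theorem of Mozes and Shah \cite{MS}, every sequence of distinct closed $H$-orbits in $\Gamma_0\bs G$ therefore equidistributes. Our measures are convex combinations of the measures of closed orbits, and the weight of any fixed finite set of orbits tends to $0$. So they converge weakly to the Haar measure. Equicontinuity in $x\in\Gamma_0\bs G$ and in $F$ gives the uniformity.
\end{proof}

Statement (\ref{equi}) does not involve $\Gamma$. From now on we work along such a sequence, choosing at each step an arbitrary subgroup $\Gamma$ of finite index in $\Gamma_0$. The symbol $o(1)$ refers to this sequence.

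\subsection{The double locus}

The set
\[
\widetilde Z^{(2)}=\{(z,\theta)\in G\times(0,\pi):z\in\widetilde Z,\ zr_\theta\in\widetilde Z\}
\]
is a union of $H'$-cosets, one for each ordered pair of unit normal vectors to two distinct members of $\cY$ that meet. Give it the measure $\nu^{(2)}$ equal to $\lambda^2$ times the Haar measure on each coset. The quotient $\Gamma\bs\widetilde Z^{(2)}/K_{q-2}$ is a finite cover of $Z^{(2)}$, on which $\theta$ is locally constant. The two projections to $Z$ lift to $(z,\theta)\mapsto z$ and $(z,\theta)\mapsto zr_\theta$.

The map $(h,\theta,h')\mapsto h^{-1}r_\theta h'$ is a submersion of $H\times(0,\pi)\times H$ onto an open subset of $G$. Its fibres are the orbits of $H'$ acting diagonally on the left. For $F\in C_c(H\times(0,\pi)\times H)$, define $F^\flat\in C_c(G)$ by
\[
F^\flat(h^{-1}r_\theta h')=\int_{H'}F(lh,\theta,lh')\,dl ,
\]
and by zero outside this open set. By invariance of Haar measure, there is a continuous function $J>0$ on $(0,\pi)$ such that
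\begin{equation}\label{J}
\int_GF^\flat u=\iiint F(h,\theta,h')\,u(h^{-1}r_\theta h')\,J(\theta)\,dh\,d\theta\,dh'
\end{equation}
for all continuous $u$. For functions $a,b$ on $\Gamma\bs\widetilde Z$, the substitution $x=zh$, $y=zr_\theta h'$ gives
\begin{multline}\label{unfold}
\int_{\Gamma\bs\widetilde Z^{(2)}}\iint F(h,\theta,h')\,a(zh)\,b(zr_\theta h')\,dh\,dh'\,d\nu^{(2)}\\
=\int_{\Gamma\bs\widetilde Z}\int_{\widetilde Z}F^\flat(x^{-1}y)\,a(x)\,b(y)\,d\nu(y)\,d\nu(x).
\end{multline}
Fix $\omega\in C_c(0,\pi)$ with $\omega\ge0$ and $\int\omega J=1$.

\begin{lem}\label{moments}
Let $A$ be a continuous compactly supported matrix-valued function.
\begin{enumerate}
\item If $A$ is defined on $G$ and $u$ is a vector-valued function in $L^2(\Gamma\bs G)$, then
\[
\int_{\Gamma\bs\widetilde Z}|R(A)u|^2\,d\nu=\|R(A)u\|^2+o(1)\|u\|^2 .
\]
\item If $A$ is defined on $H$ and $u$ is a vector-valued function in $L^2(\Gamma\bs\widetilde Z)$, then
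\[
\int_{\Gamma\bs\widetilde Z^{(2)}}\omega(\theta)\,|R(A)u(z)|^2\,d\nu^{(2)}=\|R(A)u\|^2+o(1)\|u\|^2 .
\]
The same holds with $zr_\theta$ in place of $z$.
\end{enumerate}
In both cases $o(1)$ does not depend on $u$.
\end{lem}

\begin{proof}
We prove (2). Let $F_0\in C_c(H)$ and $a\in L^1(\Gamma\bs\widetilde Z)$. In (\ref{unfold}) take $b=1$ and $F=F_0(h)\omega(\theta)F_1(h')$, where $\int F_1=1$. By (\ref{equi}) and (\ref{J}),
\[
\int\omega(\theta)\,R(F_0)a(z)\,d\nu^{(2)}=\int_HF_0\cdot\int a\,d\nu+o(1)\|a\|_1 ,
\]
uniformly for $F_0$ in a compact set.

Now $|R(A)u|^2$ is an integral, over $h_1$ in a compact subset of $H$, of contractions of functions $R(F_0)a$, where
\[
F_0(h)=A(h)\otimes A(hh_1),\qquad a(x)=u(x)\otimes u(xh_1).
\]
Since $\|a\|_1\le\|u\|^2$, integrating over $h_1$ gives the claim. For $zr_\theta$, exchange the roles of $a$ and $b$. Part (1) is proved in the same way, with (\ref{equi}) applied directly.
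\end{proof}

\section{Proof of the main results}

\subsection{Reductions}

Suppose that Theorem \ref{A} or Theorem \ref{B} is false. Then it fails in one fixed degree for a sequence of sections of $M_0$ with volumes tending to infinity, each taken in some cover $\Gamma\bs X$. Exactness descends along a finite Galois cover, by taking invariants. So we may assume that all the groups lie in $G$. By Lemma \ref{prim}, it suffices to prove the following statement along the sequence.

\begin{prop}\label{main}
\begin{enumerate}
\item If $q-1$ is admissible, then $H^{(i)}(M)\to H^{(i)}(Z)$ is eventually injective.
\item If $q-2$ is admissible, then (\ref{Lprim}) is eventually exact.
\end{enumerate}
\end{prop}

We regard cochains on $M$ and on $Z$ as vector-valued functions on $\Gamma\bs G$ and $\Gamma\bs\widetilde Z$.

\subsection{Injectivity}

Suppose that infinitely often there is $\alpha\in H^{(i)}(M)$ with $\|\alpha\|=1$ whose restriction $\alpha_Z$ to $Z$ satisfies $P\alpha_Z=0$. If $p=1$, the form $\alpha_Z$ is closed. By (\ref{As}), (\ref{kappa}) and Lemma \ref{moments}(1), $\|T_s\alpha_Z\|^2\to\kappa_s$ for each $s\ge0$. Proposition \ref{gap} gives $\kappa_s\le\delta_s^2$. Letting $s\to\infty$ we get $\kappa=0$, contrary to Theorem \ref{local}(1). This proves Proposition \ref{main}(1).

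\subsection{Exactness}

Suppose that (2) fails infinitely often. Along a subsequence we can then choose $\beta\in H^{(i)}(Z)$ such that
\begin{itemize}
\item[(a)] $\|\beta\|=1$;
\item[(b)] the two restrictions $\beta_1,\beta_2$ of $\beta$ to $Z^{(2)}$ satisfy $P(\beta_1-\beta_2)=0$;
\item[(c)] $\beta$ is orthogonal to the restriction of every element of $H^{(i)}(M)$.
\end{itemize}
Below, $A_s$, $\kappa_s$ and $\kappa$ refer to restriction from $H$ to $H'$.

\subsubsection*{The limit representation}

Let $e,e'$ run over an orthonormal basis of $V_{q-1}$, and let $\beta_e$ be the components of $\beta$. For $F\in C_c(G)$ put
\[
\Psi_{ee'}(F)=\int_{\Gamma\bs\widetilde Z}\int_{\widetilde Z}F(x^{-1}y)\,\beta_e(y)\,\beta_{e'}(x)\,d\nu(y)\,d\nu(x).
\]
By (\ref{equi}) and Schur's test,
\begin{equation}\label{schur}
|\Psi_{ee'}(F)|\le(\|F\|_1+o(1))\,\|\beta_e\|\,\|\beta_{e'}\| .
\end{equation}
Passing to a subsequence, we assume that all the numbers $\Psi_{ee'}(F)$ and $\|\beta_e\|$ converge.

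View $\beta_e\nu$ as a measure on $\Gamma\bs G$, and put $\check F(g)=F(g^{-1})$. For any functions $F_e\in C_c(G)$,
\[
\sum_{e,e'}\Psi_{ee'}(\check F_{e'}*F_e)=\Big\|\sum_eR(F_e)(\beta_e\nu)\Big\|^2_{L^2(\Gamma\bs G)}\ge0 .
\]
So the limit of $\Psi$ is of positive type, and it is bounded on $L^1(G)$ by (\ref{schur}). The Gelfand--Naimark--Segal construction gives a unitary representation $\pi$ of $G$ and vectors $\varphi(e)$ such that
\begin{equation}\label{gns}
\lim\Psi_{ee'}(F)=\la\pi(F)\varphi(e),\varphi(e')\ra,\qquad\|\varphi\|^2=\sum_e\|\varphi(e)\|^2\le1 .
\end{equation}
In particular, for every matrix-valued $B\in C_c(G)$,
\begin{equation}\label{norms}
\lim\|R(B)(\beta\nu)\|=\|\pi(B)\varphi\| .
\end{equation}

Let $\mu$ be a compactly supported matrix-valued measure on $H$ with $R(\mu)\beta=0$ throughout the sequence. Since $\nu$ is $H$-invariant, $R(F*\mu)(\beta\nu)=0$ for all $F$. By (\ref{norms}), $\pi(\mu)\varphi=0$. Apply this to the $K_{q-1}$-equivariance of $\beta$ and to the identity $T_1\beta=\beta$. It shows that $\varphi$ is a cochain of $H$ with $T_1\varphi=\varphi$. So $\varphi$ is harmonic.

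\subsubsection*{Rotational symmetry}

\begin{lem}\label{rot}
We have $\|\varphi\|=1$, and $P(\varphi|)$ is fixed by all the $\pi(r_\theta)$.
\end{lem}

\begin{proof}
Give $\Gamma\bs\widetilde Z^{(2)}$ the measure $\omega(\theta)\,d\nu^{(2)}$. The weight is constant on each component, and $\beta_1-\beta_2$ is closed if $p=1$. So (b) and Proposition \ref{gap} give
\begin{equation}\label{energy}
\|T_s\beta_1-T_s\beta_2\|^2\le\delta_s^2\|\beta_1-\beta_2\|^2 .
\end{equation}
By (\ref{As}),
\[
T_s\beta_1(z,\theta)=R(A_s)\beta(z),\qquad T_s\beta_2(z,\theta)=R(A_s)\beta(zr_\theta).
\]
By Lemma \ref{moments}(2) and (\ref{kappa}), both $\|T_s\beta_1\|^2$ and $\|T_s\beta_2\|^2$ tend to $\kappa_s$. Taking $s=0$, the right side of (\ref{energy}) is at most $4\delta_s^2+o(1)$.

For the cross term, apply (\ref{unfold}) to the entries of $F=A_s(h)\otimes\omega(\theta)A_s(h')$, and then use (\ref{gns}) and (\ref{J}). With $v_s=\pi(A_s)\varphi=T_s(\varphi|)$, this gives
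\[
\lim\la T_s\beta_1,T_s\beta_2\ra=\int\omega(\theta)J(\theta)\la v_s,\pi(r_\theta)v_s\ra\,d\theta .
\]
Thus (\ref{energy}) becomes
\[
\int\omega J\,\la v_s,\pi(r_\theta)v_s\ra\,d\theta\ge\kappa_s-2\delta_s^2 .
\]
Let $s\to\infty$ and put $v=P(\varphi|)$. By (\ref{kappa}) and (\ref{gns}),
\[
\kappa\le\int\omega J\,\la v,\pi(r_\theta)v\ra\,d\theta\le\|v\|^2=\kappa\|\varphi\|^2\le\kappa .
\]
Since $\kappa>0$, we get $\|\varphi\|=1$, and $\pi(r_\theta)v=v$ wherever $\omega(\theta)>0$. These rotations generate the circle.
\end{proof}

\subsubsection*{The contradiction}

By Lemma \ref{rot} and Theorem \ref{local}(2), there is a harmonic cochain $\alpha$ of $G$, with values in $\pi$, such that
\begin{equation}\label{one}
\la\varphi,\alpha|\ra=\|\varphi\|^2=1 .
\end{equation}

Extend $\beta$ and $\varphi$ by zero on the orthogonal complement of $V_{q-1}$ in $V_q$. Let $B_s$ be the kernel of $T_sT_1$ on $G$. Then $R(B_0)(\beta\nu)$ is a cochain on $M$, and (c) says that it is orthogonal to $H^{(i)}(M)$. If $p=1$, we have $q\ge2k+2$. So Proposition \ref{gap} applies on $M$ and gives
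\[
\|R(B_s)(\beta\nu)\|\le\delta_s\|R(B_0)(\beta\nu)\| .
\]
By (\ref{norms}), $\pi(B_s)\varphi\to0$ as $s\to\infty$. But $T_sT_1\alpha=\alpha$, so $\la\pi(B_s)\varphi,\alpha\ra=\la\varphi,\alpha|\ra$ for all $s$. This contradicts (\ref{one}). Proposition \ref{main}, and with it Theorems \ref{A} and \ref{B}, are proved. \hfill$\Box$

\subsection{Applications}

A congruence hyperbolic manifold has hyperplane sections of arbitrarily large volume, because rational hyperplanes are dense.

\begin{proof}[Proof of Corollary \ref{image}]
The condition is clearly necessary. Conversely, fix a section $Z_*$ of volume $>v$. The given classes on $Z_*$ extend to a unique class $\alpha$ on $M$. For any connected section $Z$, the given classes on $Z_*\cup Z$ also extend to $M$. By uniqueness on $Z_*$, this extension is $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pres}]
We construct $\Gamma_0$-stable locally finite sets $\mathcal S_m$ of rational subspaces of dimension $m$, for $m=n,n-1,\dots,2k$, starting from $\mathcal S_n=\{X\}$. Given $\mathcal S_m$, choose $\mathcal S_{m-1}$ so that
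\begin{itemize}
\item it contains every intersection of two members of $\mathcal S_m$ that has dimension $m-1$;
\item for each $S\in\mathcal S_m$, its members contained in $S$ form a hyperplane section of $(\Gamma_0)_S\bs S$ to which Theorem \ref{A} applies.
\end{itemize}
Finitely many orbits suffice for both conditions. Put $\mathcal S=\mathcal S_{2k}\cup\mathcal S_{2k+1}$.

Suppose that a compatible equivariant family is defined in dimensions $<m$, where $m\ge2k+2$, and let $S\in\mathcal S_m$. Two members of $\mathcal S_{m-1}$ that lie in $S$ and meet do so in a member of $\mathcal S_{m-2}$. So their classes agree on the intersection. By Theorem \ref{A}, they extend to a unique class on $\Gamma_S\bs S$. Uniqueness shows that the extended family is equivariant. Induction up to $m=n$ proves the corollary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Divide all Betti numbers by the degree of the cover. By L\"uck's approximation theorem \cite{Lu}, they converge to the $L^2$-Betti numbers of $M_0$, $Z_0$ and $Z_0^{(2)}$. For a closed hyperbolic manifold of dimension $m$, the $k$-th $L^2$-Betti number is positive if $m=2k$ and zero otherwise \cite{Do}. If $k=n/2$, we therefore have $b_k(M)>b_k(Z)$ in deep covers. If $k=(n-1)/2$, we have $b_k(Z)>b_k(M)+b_k(Z^{(2)})$ in deep covers.
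\end{proof}

\section{Generalizations and perspectives}

\subsection{Generalizations}

The proof of Proposition \ref{main} uses only (\ref{equi}) and Proposition \ref{gap}. So the base manifold may vary along the sequence, provided that the sections satisfy (\ref{equi}).

For $p\ge3$ and $pi\le q-3$, it also gives the finer statement that each primitive complex (\ref{Lprim}) with $p+2i\le q-3$ is exact.

\subsection{Perspectives}

Theorem \ref{A} is optimal, but Theorem \ref{B} is probably not, and several cases are not treated here.

The first is that of a general representation $A(\lambda)$ of $SO_0(p,q)$, in the notation of \cite{B}. The conjectures made there suggest that gluing should hold whenever the partition $(2^p)$ fits in the skew diagram $\hat\lambda/\lambda$. Our proof of Theorem \ref{local}(2) needs the Langlands parameter to lie on a minimal parabolic subgroup, and does not cover this generality.

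The second is the continuation of (\ref{L}) by the loci $Z^{(j)}$ of $j$-fold points. For hyperbolic manifolds one expects exactness at $H^k(Z^{(j)})$ when $2k<n-j$. We have proved this only for $j\le1$.

Finally, we have considered neither non-compact quotients nor non-congruence covers of hyperbolic manifolds. For the latter the spectral gap is not available.

\end{document}
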